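\documentclass[10pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Res}{Res}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}

\title{The condition number of random Toeplitz matrices\\ and the Hankel law near zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
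We prove that the smallest singular value of the $n\times n$ Toeplitz matrix generated by i.i.d.\ standard complex Gaussian variables is $n^{-1/4+o(1)}$, so that its condition number is $n^{3/4+o(1)}$. We also prove that the universal limiting spectral distribution of random Hankel matrices gives mass $x^{4/3+o(1)}$ to $[-x,x]$, and therefore has no smooth density. The tools are two estimates for determinantal ensembles, applied to zeros of random orthogonal polynomials.
\end{abstract}

\section{Introduction}
Given i.i.d.\ random variables $X_k$, $k\in\mathbb Z$, form the nonsymmetric Toeplitz matrices
\[
T_n=\left[\begin{array}{cccc}
X_0&X_{-1}&\ldots&X_{1-n}\\
X_1&X_0&\ddots&\vdots\\
\vdots&\ddots&\ddots&X_{-1}\\
X_{n-1}&\ldots&X_1&X_0
\end{array}\right]=[X_{i-j}]_{0\le i,j<n}
\]
and the Hankel matrices $H_n=[X_{i+j}]_{0\le i,j<n}$. Reversing the order of the columns shows that the singular values of $T_n$ and of $H_n$ have the same law.

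Answering a question of Bai \cite{B}, Bryc, Dembo and Jiang \cite{BDJ} proved that for real entries of variance one the spectral measure of $n^{-1/2}H_n$ converges almost surely to a universal symmetric law $\gamma_H$. They showed that $\gamma_H$ is not unimodal, and simulations led them to expect a smooth density (see \cite{SV1} for the symmetric Toeplitz law and \cite{BV} for a recent account). The top of the spectrum is well understood. Meckes \cite{M} found that the norms of these matrices are of order $\sqrt{n\log n}$, Adamczak \cite{A} proved a law of large numbers for the norm under a second moment assumption, and Sen and Vir\'ag \cite{SV2} identified the constant for symmetric Toeplitz matrices.

Much less is known about the norm of the inverse. For a matrix with i.i.d.\ subgaussian entries it is of order $n^{1/2}$, and the condition number is of order $n$ \cite{E,RV}. The corresponding question for structured matrices is a well known problem of numerical linear algebra \cite{SST,PQ}. For Toeplitz matrices, Pan and Qian \cite{PQ} obtained bounds conditional on the size of two corner entries of the inverse, and Manrique-Mir\'on \cite{MM} studied the problem through circulant embeddings. The experiments in \cite{PQ} were read as showing the same growth as for unstructured matrices. As far as we know, the correct exponent has not been found before.

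\paragraph{}
In this article we determine it. For standard complex Gaussian entries we prove that, in probability,
\[
\|T_n^{-1}\|=n^{1/4+o(1)},\qquad \|T_n\|\,\|T_n^{-1}\|=n^{3/4+o(1)} .
\]
This is Theorem \ref{main1} in Section \ref{sec_main}. A random Toeplitz matrix is thus better conditioned than a matrix with independent entries, by a power of $n$. The same estimates give
\[
\gamma_H([-x,x])=x^{4/3+o(1)}\qquad\text{as }x\to0^+,
\]
which is Theorem \ref{main2}. This second result concerns all entry distributions with finite variance, and it disproves the smoothness expected in \cite[Remark 1.1]{BDJ}.

\paragraph{}
The inverse of $H_n$ is expressed through a polynomial $p$, orthogonal with respect to a random complex measure, and its function of the second kind $q$. The zeros of $pq$ have an explicit joint density. After a randomization of the variances, the zeros lying in a large hyperbolic disc form, conditionally on the rest, a determinantal ensemble. We show that its kernel is close to the Bergman kernel, and this determines the fractional moments of $|p|$.

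Several ingredients are borrowed. The Bergman process was found by Peres and Vir\'ag \cite{PV} for zeros of Gaussian power series, and it describes outliers of Coulomb gases \cite{BGNW}. Changes of variables from moments to poles are used in the study of noisy Pad\'e approximants \cite{Ba}. Lemma \ref{transfer} adapts the change of variables method of Johansson \cite{J}. We also use one-variable averaging as in \cite{AM}, outer functions as in Khrushchev's work on simultaneous approximation \cite{Kh}, the representation of a Toeplitz matrix as a compressed diagonal matrix \cite{SV2}, and the low rank structure behind fast Toeplitz solvers \cite{MRT}.

\paragraph{}
The article is arranged as follows. Section \ref{sec_ens} contains two general lemmas on determinantal ensembles. In Section \ref{sec_op} we apply them to random orthogonal polynomials. In Section \ref{sec_toep} we return to matrices, first estimating the inverse and then proving the main results.

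\paragraph{}
The letters $C,c$ denote positive constants, not necessarily the same at each occurrence, which may depend on fixed parameters but not on $n$. We always take $n$ large. We write $\D$ and $\T$ for the unit disc and circle, $\sigma$ for the uniform probability on $\T$, $\cP_n$ for the polynomials of degree less than $n$, $\Delta(z_1,\ldots,z_M)$ for the Vandermonde determinant, and $\mu_b(z)=(z-b)/(1-\bar bz)$. The hyperbolic distance from $0$ to $r$ is $\log\frac{1+r}{1-r}$. An event is \emph{rare} if its probability is at most $\exp(-n^c)$. A quantity is \emph{negligible} if it is $O(n^{-C})$ for every $C$.

\section{Determinantal ensembles in a disc\label{sec_ens}}

Let $\Omega$ be a disc, let $h_0$ be holomorphic and without zeros near $\overline\Omega$, and put $\cH=h_0\cP_M$. For an integrable weight $w>0$, the \emph{ensemble} $(\cH,w)$ is the law on $\Omega^M$ with density proportional to
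\[
|\Delta(z_1,\ldots,z_M)|^2\prod_i|h_0(z_i)|^2w(z_i).
\]
Denote its expectation by $E_w$, and let $P_w$ be the orthogonal projection of $L^2(\Omega,w)$ onto $\cH$. Put $P=P_1$, $h=h_0\prod_i(z-z_i)$, and let $\ell_i=h/((z-z_i)h'(z_i))$ be the Lagrange basis of $\cH$. The density equals $|\det[e_l(z_i)]|^2\prod w(z_i)/M!$ for an orthonormal basis $(e_l)$. Hence Andr\'eief's identity and Cramer's rule give
\begin{gather}
E_w\prod_i g(z_i)=\det(P_wg|_{\cH}),\qquad E_w\sum_ig(z_i)=\tr(P_wg),\label{det1}\\
E_w\sum_ig(z_i)\ell_i=P_wg,\qquad E_w\sum_i\frac{|\Lambda\ell_i|^2}{w(z_i)}=|\Omega|\,\|\Lambda\|^2\label{det2}
\end{gather}
for every linear functional $\Lambda$ on $\cH$. The first formula in (\ref{det2}) goes back to \cite{EZ}. For the second, choose the basis so that $\Lambda$ vanishes on all but one of its elements. A M\"obius change of variable $\psi$ maps ensembles to ensembles, if $\cH$ is transported by the isometry $g\mapsto(g\circ\psi)\psi'$.

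Let $k_{\cH}(z)$ and $k(z)$ be the diagonal values of the reproducing kernels of $\cH$ and of the Bergman space $A^2(\Omega)$, for $w=1$. Then $k_{\cH}\le k$. The first lemma says that if few points are missing, then $\cH$ approximates all bounded holomorphic functions.

\begin{lemma}\label{approx}
Let $\Omega=\D$, $m\ge1$, $0<d<1/4$, and assume that
$\int_{|z|\le1-d/2}(k-k_{\cH})\,d^2z\le m$. Then for every $g\in H^\infty(\D)$,
\[
\|g-Pg\|_2\le C\sqrt{m^3d}\,\|g\|_\infty .
\]
\end{lemma}

\begin{proof}
We may assume that $m^3d$ is small, so that $M\ge1$. Put $\theta=k_{\cH}/k$ and $r=1-d$. The function $\sqrt{1-\theta(z)}$ is the distance from the normalized Bergman kernel at $z$ to $\cH$, so it is Lipschitz in the hyperbolic metric. Thus every point with $|z|\in\{1-d,1-2d\}$ and $\theta(z)<1/2$ is the centre of a disc of radius $cd$ which contributes at least $c$ to the integral. All such points are therefore covered by $Cm$ arcs of length $d$.

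Each of these arcs $I\subset r\T$ lies within distance $Cmd$ of a point $z_0$ with $|z_0|=1-2d$ and $\theta(z_0)\ge1/2$. Since $\log k_{\cH}$ is subharmonic, the Poisson integral of $\log(1/\theta)$ over $r\T$ is at most $C$ at $z_0$. The Poisson kernel is at least $c/(m^2d)$ on $I$. Summing over the arcs,
\[
\int\log^+\frac1{2\theta(rx)}\,d\sigma(x)\le Cm^3d .
\]
Let $O$ be the outer function in $r\D$ with $|O|^2=\min(1,2\theta)$ on $r\T$ and $O(0)>0$. Then $\int_{r\D}|1-O|^2\le 2\pi(1-O(0))\le Cm^3d$.

Let $u=g-Pg$ and $U(\zeta)=h_0(\zeta)^{-1}\int_\D\bar uh_0\,(\zeta-z)^{-1}d^2z$, so that $\bar\partial U=\pi\bar u$. For $e\in\cH$ the function $(e(z)h_0(\zeta)-h_0(z)e(\zeta))/(\zeta-z)$ belongs to $\cH$ and is orthogonal to $u$. Hence
\[
e(\zeta)U(\zeta)=\int_\D\frac{\bar u(z)e(z)}{\zeta-z}\,d^2z .
\]
For $|\zeta|=r$ take a unit vector $e$ with $|e(\zeta)|^2=k_{\cH}(\zeta)\ge c\theta(\zeta)d^{-2}$. Using the mean value property on $|z-\zeta|<d/4$ and the Cauchy--Schwarz inequality elsewhere, we get
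\[
\theta(\zeta)|U(\zeta)|^2\le Cd^2\int_\D\frac{|u(z)|^2}{|\zeta-z|^2+d^2}\,d^2z .
\]
So the mean of $|OU|^2$ over $r\T$ is at most $Cd\|u\|_2^2$. By Stokes' formula,
\[
\|u\|_2^2=\int_\D\bar ug=\frac1{2\pi i}\oint_{r\T}UOg\,d\zeta+\int_{r\D}\bar ug(1-O)+\int_{\D\setminus r\D}\bar ug ,
\]
and each term is at most $C\sqrt{m^3d}\,\|g\|_\infty\|u\|_2$ in modulus.
\end{proof}

The second lemma shows that a logarithmic derivative of a fractional moment of $h$ depends on a single element of $\cH$.

\begin{lemma}\label{force}
Let $M\ge1$, $0<\beta<2$ and $Z(b)=E_1\big[|h(b)|^{-\beta}\prod_iw_1(z_i)\big]$, where $w_1$ is an integrable weight, smooth near $b\in\Omega$. Put $w=|z-b|^{-\beta}w_1$ and let $e$ minimize $\int|e|^2w$ among $e\in\cH$ with $e(b)=1$. Then
\[
\partial_b\log Z(b)=-\frac\beta2\Big(e'(b)-\frac{{\rm p.v.}\int|e|^2w\,(z-b)^{-1}}{\int|e|^2w}\Big).
\]
\end{lemma}

\begin{proof}
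Let $e_0,\ldots,e_{M-1}$ be a $w$-orthonormal basis of $\cH$ with $e_0$ proportional to $e$. Then $e_l(b)=0$ for $l\ge1$. Differentiating (\ref{det1}) gives
\[
\partial_b\log Z=-\frac\beta2\Big(\frac{h_0'(b)}{h_0(b)}-\sum_l\Big\langle\frac{e_l}{z-b},e_l\Big\rangle_w\Big).
\]
The sum over $l\ge1$ is the trace of the operator $g\mapsto(g-g(b)e)/(z-b)$ on $\cH$. In the basis $(z-b)^lh_0$ only the first diagonal entry of this operator can be nonzero, and it equals $h_0'(b)/h_0(b)-e'(b)$.
\end{proof}

\section{Random orthogonal polynomials\label{sec_op}}

The goal of this section is Proposition \ref{moments}. We first describe the zeros, then show that a slow change of variances has an explicit effect, and then use this freedom to reach the setting of Section \ref{sec_ens}.

\subsection{The zeros and some crude estimates}
Let $4n\le N\le5n$. Take distinct \emph{nodes} $x_1,\ldots,x_N\in\T$ and weights $\tau_j=v_jf_j$, where $v_j>0$ and the $f_j$ are i.i.d.\ standard complex Gaussian variables. Put $t(F)=\sum_j\tau_jF(x_j)$. If the nodes are the $N$-th roots of unity and $v_j=N^{-1/2}$, then any $N$ consecutive moments $t(x^k)$ are i.i.d.\ standard Gaussian variables.

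Almost surely $D=\det[t(x^{k+l})]_{k,l<n}\ne0$, so there is a unique monic $p$ of degree $n$ with $t(pF)=0$ for $F\in\cP_n$. Set
\[
q(z)=t\Big(\frac{p}{z-\cdot}\Big),\qquad h=pq,\qquad R=q/p .
\]
By orthogonality,
\begin{equation}\label{uq}
u(z)q(z)=\sum_j\frac{\tau_ju(x_j)p(x_j)}{z-x_j}\qquad\text{for }u\in\cP_{n+1}.
\end{equation}
In particular $R(z)=p(z)^{-2}t(p^2/(z-\cdot))$. By (\ref{uq}) this expression is stationary with respect to $p$, so
\begin{equation}\label{dR}
\frac{\partial}{\partial\tau_j}\log R(z)=\frac{p(x_j)^2}{(z-x_j)h(z)} .
\end{equation}
By Heine's formulas, $Dp(z)$ and $Dq(z)$ are, up to sign, the Hankel determinants of orders $n$ and $n+1$ for the weights $\tau_j(z-x_j)$ and $\tau_j/(z-x_j)$. Like $D$, they are affine in each $\tau_j$. For any such nonzero polynomial $F$, the variable $v_j\partial_{\tau_j}\log F$ is zero or has the form $1/(f_j-a)$ with $a$ independent of $f_j$. Therefore
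\begin{equation}\label{wegner}
\|v_j\partial_{\tau_j}\log F\|_{L^r}\le C_r,\qquad
\Big\|\frac{v_jp(x_j)^2}{(z-x_j)h(z)}\Big\|_{L^r}\le C_r\qquad(1\le r<2).
\end{equation}

Since $q=O(z^{-n-1})$ at infinity, $h=c_0\prod_{i<N}(z-z_i)/\prod_j(z-x_j)$. Give $z_i$ the sign $\epsilon_i=-1$ if it is a zero of $p$ and $\epsilon_i=1$ if it is a zero of $q$. We list the zeros in random order.

\begin{lemma}\label{density}
For each sign sequence with $n$ minuses, the density of $(c_0,z_1,\ldots,z_{N-1})$ is
\begin{equation}\label{dens}
\frac{1}{\pi^N(N-1)!\,|c_0|^2}\,\frac{|\Delta(x)|^2|\Delta(z)|^2}{\prod_{i,j}|z_i-x_j|^2}\,\prod_j|f_j|^2e^{-|f_j|^2},
\end{equation}
where $v_jf_j=c_0\prod_i(x_j-z_i)^{\epsilon_i}\prod_{l\ne j}(x_j-x_l)^{-1}$.
\end{lemma}

\begin{proof}
The last formula says that $\tau_j=\Res_{x_j}R$. Conversely, if $\tau$ is defined by this formula, then the expansion of $q$ in partial fractions and its decay at infinity give the orthogonality of $p$. So the correspondence is one-to-one off null sets. The Jacobian matrix of $(\log c_0,z)\mapsto(\log\tau_j)$ has columns $(1)_j$ and $(\epsilon_i/(z_i-x_j))_j$, and Cauchy's determinant formula gives (\ref{dens}).
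\end{proof}

Fix $\delta\in(0,1/10)$ and put
\[
d_0=n^{-1+\delta},\qquad J=n^{\delta/10^4},\qquad K=J^{10},\qquad\Gamma=K^{24}.
\]
Note that $nd_0\ge\Gamma^{40}$. Let $S\subset\T$ consist of one to three points, and let $\lambda(z)=d_0+{\rm dist}(z,S)$. A \emph{profile} is a function $\phi=\re\Phi$, where $\Phi$ is holomorphic and bounded by $\Gamma$ on $\{|z|<1+\lambda(z)/\Gamma\}$. An example is $\log|1-\bar bz|$, if $1-|b|\ge d_0$ and $b$ lies on a radius ending in $S$. We write $\E_\phi$ when the nodes are the roots of unity and $v_j=e^{\phi(x_j)}/\sqrt N$. Our main object is
\[
Y(y,b)=\sqrt N\,\frac{|p(y)|^2e^{\phi(y)}}{|h(b)|},\qquad y\in\T,\ b\in\D .
\]
We will use the following consequence of de la Vall\'ee Poussin's interpolation formula at roots of unity:
\begin{equation}\label{vp}
|F(y)|\le C\sum_j\frac{|F(x_j)|}{1+N^2|y-x_j|^2}\qquad(y\in\T,\ \deg F\le3N/4).
\end{equation}

\begin{lemma}\label{crude}
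Let $\mathsf M=\max_jv_j|p(x_j)|^2$, $U_h=\log(|h|/\mathsf M)$ and $U_p=\log|p|-n\log^+|z|-\frac12\log\mathsf M$. Let $|z|\le4$, $z\notin\T$.
\begin{itemize}
\item[(a)] For all nodes and variances, $\E e^{|U_h(z)|/2}\le n^C||z|-1|^{-1/2}$.
\item[(b)] If $\sup_\T|F|\le n\max_j|F(x_j)|$ for $F\in\cP_{n+1}$, then
$\E e^{|U_p(z)|/4}\le n^Ce^{\max_j|\log v_j|}\,||z|-1|^{-1/2}$.
\item[(c)] If $\phi$ is a profile, $|b|\le1-1/n$ and $1\le r<2$, then
\[
\|Y(y,b)\|_{L^r}\le C_rn|y-b|,\quad \E_\phi\sup_yY(y,b)\le Cn^2,\quad \E_\phi e^{|\log|R(b)|-\phi(b)|/4}\le n^C .
\]
\end{itemize}
The same holds when $p$ has degree $n+o(n)$.
\end{lemma}

\begin{proof}
We have $|h(z)|\le\mathsf M\sum|f_j|/||z|-1|$, and $\E(\mathsf M/|h(z)|)\le CN$ by (\ref{wegner}). This gives (a). In (b), the upper bound for $U_p$ follows from the maximum principle. The lower bound follows from $p=h/q$ and (\ref{uq}) with $u=1$ or $u=z^n$.

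For (c), the Taylor polynomials $u_\pm$ of $e^{\pm\Phi/2}$ of degree $\lfloor n/2\rfloor$ satisfy $|u_\pm|=(1+o(1))e^{\pm\phi/2}$ on $\overline\D$, since $nd_0\ge\Gamma^{40}$. The bounds for $Y$ follow from (\ref{vp}) for $pu_+$, (\ref{wegner}) and Minkowski's inequality in $L^{2r}$. Moreover, (\ref{vp}) for $pu_+$ and (\ref{uq}) for $u_-$ show that both $|p|^2e^\phi$ and $|q|^2e^{-\phi}$ are at most $n^C\mathsf M(1+\sum|f_j|)^2$ at $b$. Dividing them by $|h|$ gives $(|R|e^{-\phi})^{\mp1}$, so the last bound follows from (a).
\end{proof}

\subsection{Changing the variances}
Fix $s\in(1/2,1)$. For $m\in\{1,2\}$, $\by\in\T^m$ and $\bb\in\D^m$ put $\cY(\by,\bb)=\prod_{a\le m}Y(y_a,b_a)^s$. By Lemma \ref{crude}(c), $\E_\phi\cY^{1+c}\le n^C$, so rare events contribute a negligible amount to $\E_\phi\cY$.

\begin{lemma}\label{transfer}
For every profile $\phi$ there is a diffeomorphism $\xi$ of $\T$, with $|\xi(y)-y|\le d_0/K$ and $||\xi'|-1|\le1/K$, such that
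\[
\E_\phi\cY(\by,\bb)=(1+O(1/K))\,\E_0\cY(\xi(\by),\bb)+\text{a negligible term},
\]
whenever the $b_a$ lie on radii ending in $S$ and $1-|b_a|\ge d_0$. The errors are uniform.
\end{lemma}

\begin{proof}
Adding a constant to $\phi$ does not change the law of $Y$, so let $\Phi(0)=0$. Put $\Phi^*(z)=\overline{\Phi(1/\bar z)}$ and $V_k=\{||z|-1|<2^{-k}\lambda(z)/\Gamma\}$. Take a smooth cutoff $\chi$, supported in $V_1$ and equal to $1$ on $V_2$, with $|\nabla\chi|\le C\Gamma/\lambda$. Define
\[
\xi(z)=z\exp\Big(\chi(z)\frac{\Phi(z)-\Phi^*(z)}{2n}\Big).
\]
Then $|\xi-{\rm id}|\le C\Gamma/n$ and $|\nabla(\xi-{\rm id})|\le C\Gamma^2/(n\lambda)$. So $\xi$ is a diffeomorphism of the plane. It preserves $\T$, fixes the $b_a$ and is holomorphic on $V_2$. The \emph{target model} has nodes $\xi(x_j)$ and variances $|\xi'(x_j)|/N$, and in it $Y$ is defined with $\phi=0$. We compare both sides of the assertion with the target model. Throughout we replace $\cY$ by $\min(\cY,n^{\log n})$, which changes both sides by a negligible amount.

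\emph{Step 1.} In the target model the covariances of the moments $t(x^k)$, $-n\le k<2n$, are the averages over the roots of unity of $z\xi'\xi^{l-1}$, $|l|<3n$. This function has mean $\delta_{l0}$ on $\T$. It is holomorphic and bounded by $e^{C\Gamma}|z|^l$ for $||z|-1|<d_0/(4\Gamma)$. Since $N-|l|\ge n$, its average differs from its mean by at most $\exp(-cnd_0/\Gamma)$. So these moments can be coupled with i.i.d.\ standard ones off a rare event, and Lemma \ref{crude}(b) applies to the target model.

These moments determine $p$. They also determine $q(b_a)$ up to the term $b_a^n\,t(x^{-n}p/(b_a-x))$, whose relative size is at most $e^{-nd_0/2}$ off a rare event, by Lemma \ref{crude}(a). So the target model and $\E_0$ give the same expectation, within the stated errors.

\emph{Step 2.} In either the model $\E_\phi$ or the target model, let $\nu$ be the counting measure of the zeros of $h$ minus that of the nodes. Let $\nu_p$ be the counting measure of the zeros of $p$ minus $n\sigma$. These are the Laplacians of $U_h/2\pi$ and $U_p/2\pi$. Call a configuration \emph{regular} if
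\begin{equation}\label{tame}
\Big|\int F\,d\nu\Big|+\Big|\int F\,d\nu_p\Big|\le\Gamma^4\sup|F|
\end{equation}
for all bounded Borel $F$ harmonic on $V_3$, and if $|\sum_{j\in I}(1-|f_j|^2)|\le K\sqrt{\#I}$ for every set $I$ of consecutive nodes.

We claim that irregular configurations are rare in both models. For the second condition use Bernstein's inequality. For the first, cover $\{|z|\le3\}$ by $C\Gamma^2\log n$ discs of bounded overlap, of radius $\lambda/(100\Gamma)$ with $\lambda$ evaluated at the centre. Take a partition of unity $(\eta)$ subordinate to the doubled discs. By Lemma \ref{crude} and Jensen's inequality, off a rare event the means of $|U_h|$ and $|U_p|$ over all tripled discs are at most $C\Gamma$.

A tripled disc which meets $\T$ lies in $V_3$. Moving the Laplacian onto $\eta F$, we bound the integrals of $\eta F$ by $C\Gamma\sup|F|$. On any other tripled disc both measures are positive, and testing against a bump function bounds their mass on the doubled disc by $C\Gamma$. Outside the covered region the measures are positive too, and their mass is $O(\Gamma^3\log n)$ because the total masses are $-1$ and $0$. This proves the claim.

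\emph{Step 3.} Map a configuration of the first model to one of the target model by applying $\xi$ to all zeros, keeping $c_0$ and the signs. Suppose that the configuration or its image is regular. The remaining case is rare for both laws. We have $\xi(V_2)\supset V_3$, and $n(\sigma-\xi_*\sigma)$ has total variation at most $C\Gamma^2\log n$. So in both cases the original configuration satisfies (\ref{tame}), with $2\Gamma^4$, for all $F$ harmonic on $V_2$.

Let $\kappa(z,z')=\log|(\xi(z)-\xi(z'))/(z-z')|$, and let $\kappa(z,z)$ be half the logarithm of the Jacobian of $\xi$. This kernel is harmonic on $V_2$ in each variable, and
\[
|\kappa(z,z')|\le\frac{C\Gamma^2}{n(\lambda(z)+|z-z'|)} .
\]
Write $\cK\nu(z)=\int\kappa(z,z')d\nu(z')$. Then $\cK\nu$ and $\cK\nu_p$ are harmonic on $V_2$, and they are bounded everywhere by $C\Gamma^6/(n\lambda)$.

For $z\in V_2$ and $z'\in\T$, the kernel $\kappa$ equals the real part of the difference quotient of $z(\Phi-\Phi^*)/2n$, up to $O(\Gamma^4n^{-2}(\lambda(z)+|z-z'|)^{-2})$. The $\sigma$-mean in $z'$ of the difference quotient of $z\Phi$ is its value at $z'=0$, namely $\Phi(z)$. For $z\Phi^*$ it is the value at infinity, namely $0$. Hence
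\[
2n\cK\sigma=\phi+O(\Gamma^4/(n\lambda))\qquad\text{on }V_2 .
\]
It follows that $Y(\xi(y),b_a)$ for the image equals $Y(y,b_a)$ times
\[
\exp\big(2\cK\nu_p(y)+2n\cK\sigma(y)-\phi(y)-\cK\nu(b_a)\big)=1+O(1/K).
\]

It remains to compare the densities (\ref{dens}). Together with the Jacobian of our map, the middle factor is multiplied by
\[
\exp\Big(\int\cK\nu\,d\nu+\int\kappa(z,z)\,d\nu(z)\Big)=1+O\Big(\frac{\Gamma^{10}}{nd_0}\Big).
\]
The number $|f_j|$ is multiplied by $e^{g(x_j)}$, where
\[
g(z)=\cK\nu(z)-2\cK\nu_p(z)+\tfrac12\kappa(z,z)+\phi(z)-2n\cK\sigma(z).
\]
This function is harmonic and $O(\Gamma^6/(n\lambda))$ on $V_2$, so $|\nabla g|\le C\Gamma^7/(n\lambda^2)$ on $\T$. The logarithm of the last factor in (\ref{dens}) changes by
\[
\sum_j2g(x_j)(1-|f_j|^2)+O\Big(\sum_jg(x_j)^2|f_j|^2\Big),
\]
where $f_j$ may be taken from whichever configuration is regular. Split $\T$ into $O(\log n)$ arcs on which $\lambda$ varies by a bounded factor, and sum by parts on each. The change is $O(K\Gamma^8(nd_0)^{-1/2})$. So the ratio of the densities is $1+O(1/K)$.
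\end{proof}

\subsection{The conditional law of the zeros\label{sec_cond}}
Fix $b_0$ with $1-|b_0|\ge d_0$, lying on a radius ending in $S$. Let $\zeta=\mu_{b_0}(z)$, let $\rho$ be either $1-1/K$ or $1-100/K$, and let $\Omega=\{|\zeta|<\rho\}$. We now randomize both the profile and the degree. Put $A=K^{20}$. Let $\gamma_0,\gamma_1,\ldots$ be standard complex Gaussian variables, and let $L$ be an integer with $\p(L=l)$ proportional to $e^{-|l|/A}$ for $|l|\le AK^2$. They are independent of each other and of the $f_j$. Take $p$ of degree $n+L$ and
\[
\phi=A\re\sum_{k\ge0}\gamma_k\rho^{k/2}\zeta^k-2L\log|1-\bar b_0z| .
\]
Denote the resulting law and expectation by $\mathbf P$ and $\mathbf E$. On the domain in the definition of a profile we have $|\zeta|\le1+C/\Gamma$. So $\phi$ is a profile if $|\gamma_k|\le3K(k+1)$ for all $k$.

Let $z_1,\ldots,z_M$ be the zeros of $h$ in $\Omega$ and $\zeta_i=\mu_{b_0}(z_i)$. For $z\in\T$,
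\[
\log|z-z_i|=\log|1-\bar b_0z|-\log|1+\bar b_0\zeta_i|-\re\sum_{k\ge1}\frac{\bar\zeta_i^k\zeta^k}k .
\]
We can therefore write
\begin{equation}\label{split}
\phi=\phi^\circ+\sum_{i\le M}\epsilon_i\log|1-\bar z_iz|\qquad\text{on }\overline\D,
\end{equation}
where $\phi^\circ$ has the same form as $\phi$, with parameters $L^\circ=L+\frac12\sum\epsilon_i$ and $\gamma^\circ_k$ satisfying $|\gamma_k-\gamma_k^\circ|\le MA^{-1}\rho^{k/2}\log K$. Let $\cF$ be generated by $c_0$, $M$, $\gamma^\circ$ and the zeros outside $\Omega$ with their signs. Then $L^\circ$, $h_0=h/\prod_{i\le M}(z-z_i)$ and $\cH=h_0\cP_M$ are $\cF$-measurable. The \emph{ideal law} of $(z_i,\epsilon_i)_{i\le M}$ is the ensemble $(\cH,1)$ with independent fair signs.

\begin{lemma}\label{gibbs}
There is $\cG\in\cF$ with $\mathbf P(\cG^c)\le e^{-K}$, on which $\phi$ is a profile, $M\le K^3$, and the conditional law of $(z_i,\epsilon_i)_{i\le M}$ given $\cF$ has density $1+O(K^{-13})$ with respect to the ideal law.
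\end{lemma}

\begin{proof}
By (\ref{split}), all $|f_j|$ are $\cF$-measurable. By Lemma \ref{density} and the Cameron--Martin formula, the density in question is proportional to
\[
\mathbf 1_{\{|L|\le AK^2\}}\exp\Big(-|L|/A-\sum_k(|\gamma_k|^2-|\gamma_k^\circ|^2)\Big).
\]
Let $\cG$ be the event that $M\le K^3$, $|L^\circ|\le AK^2/2$ and $|\gamma^\circ_k|\le2K(k+1)$ for all $k$. On $\cG$ the indicator equals $1$ and the exponent varies by $O(K^7/A)$. To estimate $\mathbf P(\cG^c)$, test $\nu$ against a cutoff equal to $1$ on $\Omega$. This bounds $M$ by $CK$ times the mean of $|U_h|$ over the annulus $\rho<|\zeta|<(1+\rho)/2$. By Lemma \ref{crude}(a), $\mathbf P(M>K^3)\le n^Ce^{-cK^2}$. The other conditions follow from the tails of $\gamma_k$ and $L$.
\end{proof}

We now verify the hypothesis of Lemma \ref{approx}. For the rest of this subsection we use the coordinate $\zeta$, so that $\cH\subset A^2(\rho\D)$.

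\begin{lemma}\label{full}
Off a rare event, $\int_{|\zeta|\le1-1/J}(k-k_{\cH})\,d^2\zeta\le J^{1/4}$.
\end{lemma}

\begin{proof}
Let $\psi$ be a smooth radial function with values in $[0,1]$, equal to $1$ for $|\zeta|\le1-1/J$ and to $0$ for $|\zeta|\ge1-1/(2J)$, with derivatives of order $l\le 2$ bounded by $CJ^l$. For $u\in[0,1]$ let $w=e^{-u\psi}$ and $\Psi=\prod_iw(\zeta_i)$. Let $\Pi$ be the Bergman projection, and put
\[
W_u=\det(Pw|_{\cH}),\qquad W^*_u=\det(\Pi w|_{A^2}).
\]
The monomials $\zeta^{k-1}$, $k\ge1$, are $w$-orthogonal. After normalizing them, let $a_k$ and $\pi_k$ be the diagonal entries of multiplication by $\psi$ and of $P_w$. Both lie in $[0,1]$, and $a_k\le Ce^{-k/(2J)}$. Since $\psi$ is radial,
\begin{equation}\label{dW}
\frac d{du}\log W_u=-\sum_ka_k\pi_k,\qquad\frac d{du}\log W_u^*=-\sum_ka_k .
\end{equation}
In particular $W_u\ge e^{-CJ}$. We will show by integration by parts that $\pi_k$ is close to $1$ on average.

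For $k\le J^2$ let
\[
I_k=\frac1{\pi i}\oint_{|\zeta|=\rho}(\log|R|-\phi)\,\zeta^{k-1}d\zeta .
\]
By (\ref{split}), $\log|R|-\phi-\sum\epsilon_i\log|\mu_{\zeta_i}(\zeta)|$ is $\cF$-measurable. Hence
\begin{equation}\label{Ik}
I_k=I_k^\circ-\frac{1-\rho^{2k}}k\sum_i\epsilon_i\zeta_i^k
\end{equation}
with $I_k^\circ$ measurable with respect to $\cF$. By Lemma \ref{crude}(c) we may shrink $\cG$ so that $|I_k^\circ|\le K^3$ on $\cG$ for all $k\le J^2$, and $\mathbf P(\cG^c)\le2e^{-K}$. Put $Q_u=\mathbf E[W_u;\cG]\ge e^{-CJ}$.

Consider the flow, with complex parameter $\alpha$,
\[
\tau_j\mapsto\tau_j\exp(\alpha\zeta(x_j)^{-k}),\qquad\gamma_k\mapsto\gamma_k+\bar\alpha\rho^{-k/2}/A,
\]
and let $\partial$ be $\partial/\partial\alpha$ at $\alpha=0$. The flow shifts $\gamma_k$ and only rotates the $f_j$. Therefore
\begin{equation}\label{ibp}
\mathbf E[\Psi\,\partial I_k]+\mathbf E[I_k\,\partial\Psi]=A^{-1}\rho^{-k/2}\,\mathbf E[\gamma_kI_k\Psi].
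\end{equation}
To justify this, note that apart from a term linear in $\phi$, both $I_k$ and $\log\Psi$ are integrals of $\log|D|$, $\log|Dp|$ and $\log|Dq|$ against fixed measures. They are thus absolutely continuous along almost every line of the flow. By (\ref{wegner}) their derivatives have $L^{3/2}$ norm at most $n^C$. Since $\log|R|=U_h-2U_p$ in $\D$, every fixed moment of $I_k$ is at most $n^C$ by Lemma \ref{crude}. These bounds also show that $\cG^c$ contributes at most $n^Ce^{-cK}=o(Q_u/K)$ to (\ref{ibp}).

Let $\ell_i$ be the Lagrange basis in the coordinate $\zeta$, and let $\omega_i$ be the coefficient of $\zeta^{k-1}$ in $\ell_i$. By (\ref{dR}), the residue of $\partial\log R$ at $z_i$ is
\[
-\epsilon_i\,\partial z_i=\frac1{h'(z_i)}\sum_j\frac{\zeta(x_j)^{-k}\tau_jp(x_j)^2}{z_i-x_j}
=\Res_{b_0}\frac{\zeta(z)^{-k}h(z)}{(z-z_i)h'(z_i)} .
\]
The second equality is the residue theorem, as $h=O(1/z)$ at infinity. Thus $\partial\zeta_i=-\epsilon_i\omega_i$. Since $\partial\phi=\bar\zeta^k/2$, we get
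\[
\partial I_k=\sum_i\omega_i\zeta_i^{k-1}-\rho^{2k},\qquad
\partial\Psi=u\Psi\sum_i\epsilon_i\omega_i\,\partial_\zeta\psi(\zeta_i).
\]
By (\ref{det1}) and (\ref{det2}),
\[
E_w\sum\omega_i\zeta_i^{k-1}=\pi_k,\qquad E_w\sum|\omega_i|^2\le CJ^2,\qquad E_w\sum|\nabla\psi(\zeta_i)|^2\le CJ^3 .
\]
So under the ideal law the mean of $\Psi\partial I_k$ is $W_u(\pi_k-\rho^{2k})$. In the mean of $I_k\partial\Psi$, averaging over the signs removes $I_k^\circ$ and leaves only the diagonal terms coming from (\ref{Ik}). This mean is therefore $O(J^{5/2}W_u/K)$. On $\cG$ we have $|I_k|\le2K^3$ and $E_w\sum|\omega_i|\le K^2$, so passing from the ideal law to the true one costs $O(K^{-7}W_u)$. The right hand side of (\ref{ibp}) is smaller still. We conclude that
\[
\mathbf E[W_u(1-\pi_k);\cG]\le CJ^{-7}Q_u\qquad(k\le J^2).
\]
By (\ref{dW}), $\frac d{du}\log(Q_u/W_u^*)\le1$, and so $\mathbf E[W_1/W_1^*;\cG]\le e$.

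Finally let $B=\Pi(1-e^{-\psi})\Pi$ and $B'=B^{1/2}(\Pi-P)B^{1/2}$. Then $0\le B,B'\le1$ and
\[
\frac{W_1}{W_1^*}=\frac{\det(1-B+B')}{\det(1-B)}\ge\det(1+B')\ge e^{\tr B'/2}.
\]
As $\tr B'=\int(1-e^{-\psi})(k-k_{\cH})$, Markov's inequality ends the proof.
\end{proof}

\subsection{Moment estimates}
Let $\cG'\in\cF$ be the part of $\cG$ on which the conclusion of Lemma \ref{full} holds. From now on we condition on $L=0$. This event has probability at least $1/(3A)$ and, given $\cF$, depends only on the signs. So the complement of $\cG'$ remains rare, and on $\cG'$ the conditional law of the $z_i$ still has density $1+O(K^{-13})$ with respect to $(\cH,1)$. By (\ref{split}), $\cY(\by,\bb)$ is an $\cF$-measurable factor, independent of $\bb$, times the variable under the expectation in
\[
Z(\by,\bb)=E_1\prod_{a\le m}\Big(|h(b_a)|^{-s}\prod_{i\le M}|y_a-z_i|^s\Big).
\]
We will compare $Z$ with
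\[
\Theta(\by,\bb)=\prod_a(1-|b_a|^2)^{s/2}\prod_{a,a'}|y_{a'}-b_a|^{s^2/2}\,|1-\bar b_{a'}b_a|^{-s^2/4}.
\]

A \emph{step} moves a point $b$ from $b_0$ along a hyperbolic segment of length at most $1$. We allow two kinds of steps.
\begin{itemize}
\item[(i)] All $b_a$ are equal to $b$. We then put $\beta=ms$ and $\beta'=0$.
\item[(ii)] We have $m=2$, one of the $b_a$ is $b$, and the other pair $(y',b')$ stays fixed and satisfies
\begin{equation}\label{near}
|y'-b'|\le C\min(1-|b'|,|y'-b|).
\end{equation}
We then put $\beta=\beta'=s$, and choose $\rho$ so that $b'$ is at hyperbolic distance at least $1$ from $\partial\Omega$.
\end{itemize}

\begin{lemma}\label{step}
On $\cG'$, a step changes $\log(Z/\Theta)$ by at most $C$. For every $\eta>0$ there is $R_0$ such that, for large $n$, the change is at most $\eta$ if the step is of the first kind or the hyperbolic distance from $b_0$ to $b'$ exceeds $R_0$.
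\end{lemma}

\begin{proof}
Apply Lemma \ref{force} in $\Omega$. The weight is $w=|\mu_b|^{-\beta}|\mu_{b'}|^{-\beta'}|F|^2$, where
\[
F(z)=(1-\bar bz)^{-\beta/2}(1-\bar b'z)^{-\beta'/2}\prod_a(1-\bar y_az)^{s/2}.
\]
Now let $\zeta=\mu_b(z)$, $\tilde\Omega=\mu_b(\Omega)$, $\tilde b=\mu_b(b')$ and $\tilde w=|\zeta|^{-\beta}|\mu_{\tilde b}(\zeta)|^{-\beta'}$. Note that $(1-C/K)\D\subset\tilde\Omega\subset\D$. Write $eF$ as a constant times $\mu_b'\cdot\tilde e\circ\mu_b$, with $\tilde e(0)=1$. We have $(z-b)^{-1}=(\zeta^{-1}+\bar b)/(1-|b|^2)$, and a direct differentiation gives
\[
\partial_b\log\Theta=-\frac\beta2\Big(\frac{\bar b}{1-|b|^2}-\frac{F'(b)}{F(b)}\Big).
\]
So Lemma \ref{force} becomes
\begin{equation}\label{err}
(1-|b|^2)\,\partial_b\log\frac Z\Theta=-\frac\beta2\Big(\tilde e'(0)-\frac{{\rm p.v.}\int_{\tilde\Omega}|\tilde e|^2\tilde w\,\zeta^{-1}}{\int_{\tilde\Omega}|\tilde e|^2\tilde w}\Big).
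\end{equation}
The function $\tilde e$ minimizes $\int|\tilde e|^2\tilde w$ among the elements of $\tilde F\tilde\cH$ equal to $1$ at $0$. Here $\tilde\cH$ is the transport of $\cH$ and, since the exponents in $F$ add up to zero,
\[
\tilde F(\zeta)=\frac{F(z)}{F(b)}=\big(1-\overline{\tilde b}\zeta\big)^{-\beta'/2}\prod_a\big(1-\overline{\mu_b(y_a)}\zeta\big)^{s/2}.
\]
Condition (\ref{near}) gives $|\mu_b(y')-\tilde b|\le C(1-|\tilde b|)$, so $|\tilde F|\le C$ in $\D$. Since $2s<2$, the functions $1/\tilde F$ form a relatively compact subset of $A^2(\D)$. By Lemmas \ref{approx} and \ref{full}, the distance from any fixed polynomial to $\tilde\cH$ is $O(J^{-1/8})$. Hence the distance from $1$ to $\tilde F\tilde\cH$ in $A^2(\tilde\Omega)$ tends to zero, uniformly.

The singularities of $\tilde w$ are integrable and stay at hyperbolic distance at least $1$ from $\partial\tilde\Omega$. By the mean value property, the $\tilde w$-norm is thus uniformly equivalent to the unweighted norm on holomorphic functions. It follows that $c\le\int|\tilde e|^2\tilde w\le\int\tilde w+o(1)$.

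In particular $\tilde e$ and $\tilde e'$ are bounded for $|\zeta|\le1/2$. For steps of the second kind, (\ref{err}) is then $O(|\tilde b|^{-s})$, which is integrable along the step. Suppose next that $\beta'=0$ or $|\tilde b|\to1$. Then $\int\tilde w\to\int_\D|\zeta|^{-\beta}$. Since $\tilde w\ge|\zeta|^{-\beta}$, and $\tilde e-1$ is orthogonal to $1$ for radial weights on centred discs, we get $\tilde e\to1$ locally uniformly. Moreover $|\tilde e|^2\tilde w\to|\zeta|^{-\beta}$ in $L^1$, and $|\mu_{\tilde b}|^{-\beta'}\to1$ smoothly near $0$. So (\ref{err}) tends to zero.
\end{proof}

For $b\in\D$ write $d=1-|b|$ and $I_b=\{y\in\T:|y-b|\le10d\}$.

\begin{prop}\label{moments}
Let $s\in(1/2,1)$, $\eps>0$ and $\vartheta=s/2+s^2/4$. Let $d\ge n^{-4/5}$, $\phi=\log|1-\bar bz|$ and $S_b=d^{-1}\int_{I_b}Y(y,b)^sd\sigma(y)$. Then, for large $n$,
\[
\E_\phi S_b\ge n^{-\eps}(nd)^{\vartheta},\qquad\E_\phi S_b^2\le n^\eps(nd)^{2\vartheta}.
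\]
\end{prop}

\begin{proof}
Fix $y_1^*,\ldots,y_m^*\in\T$ within distance $11d$ of $b$. For $l\in[1,3]$ let $\mathcal E_l(\bb)$ be the integral of $\E_0\cY(\by,\bb)/\Theta(\by,\bb)$ over $\{\by:|y_a-y_a^*|\le ld_0\text{ for all }a\}$.

Suppose that $\bb$ and $\bb'$ differ by a step inside $\{|z|\le1-d_0\}$. Let $S$ consist of the directions of the points involved. In the randomized model, Lemma \ref{step} compares the expectations of $\mathbf 1_{\cG'}\cY/\Theta$ at $\bb$ and at $\bb'$. At a negligible cost we may replace $\cG'$ by the event that $\phi$ is a profile. Now apply Lemma \ref{transfer} for each value of $\phi$ and substitute $\xi(\by)$ for $\by$, which changes $\Theta$ by a factor $1+O(1/K)$. We obtain
\begin{equation}\label{chain}
\mathcal E_l(\bb')\le e^{2\eta}\,\mathcal E_{l+2/K}(\bb)+\text{a negligible term},
\end{equation}
and the same with $\bb$ and $\bb'$ exchanged. For a step of the second kind within distance $R_0$ of the fixed point, $e^{2\eta}$ must be replaced by $C$.

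Start from $b_a=(1-d_0)y_a^*$. If $m=1$, move along a geodesic to $b$. If $m=2$, let $d_*=\min(d,d_0+|y_1^*-y_2^*|)$. First move $b_1$ radially to $(1-d_*)y_1^*$. Then move $b_2$ radially to $(1-d_*)y_2^*$ and along a geodesic to $b_1$. Finally move the double point along a geodesic to $b$. Condition (\ref{near}) holds throughout. There are $O(\log n)$ steps, and only $O(R_0)$ of them are exceptional. Since $\eta$ is arbitrary, iterating (\ref{chain}) compares the initial and final values of $\mathcal E$ up to a factor $n^{o(1)}$, a change $o(1)$ in $l$ and a negligible term. Along this path $\Theta$ is multiplied by a quantity of order
\begin{equation}\label{gain}
(d/d_0)^{\vartheta}\quad(m=1),\qquad(d/d_0)^{2\vartheta}(d/d_*)^{s^2/2}\quad(m=2).
\end{equation}

At the initial position, Lemma \ref{crude}(c) gives $\E_0\cY\le C(nd_0)^2$. For $m=1$ we also need a lower bound. Taking $u=\sum_{k\le n}\bar b_1^kx^k$ in (\ref{uq}), we get
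\[
|R(b_1)|^{1/2}=\frac{|q(b_1)|}{|h(b_1)|^{1/2}}\le CN^{-3/4}\sum_j|f_j|\,Y(x_j,b_1)^{1/2}\frac{d_0}{|x_j-b_1|^2}.
\]
The mean of the right hand side is at most $Cn^{1/4}(nd_0)^{1/2}$. As $\log|p|$ is subharmonic, the Poisson integral at $b_1$ of $\log Y(\cdot,b_1)$ is at least $\log(\sqrt N/|R(b_1)|)$. Hence the function
\[
y\mapsto\E_0\log\frac{Y(y,b_1)}{n|y-b_1|}
\]
has Poisson integral at least $-2\log(nd_0)-C$, while it is bounded above by $C$. The arc $|y-y_1^*|\le d_0$ has harmonic measure at least $c$. By Jensen's inequality, the mean of $\E_0Y^s$ over this arc is at least $(nd_0)^{-C}$, where $C$ does not depend on $\delta$.

Now combine these bounds with (\ref{gain}) and sum over the positions of the $y_a^*$. The factor $(d/d_*)^{s^2/2}$ has bounded mean, because $s^2/2<1$. One more application of Lemma \ref{transfer} passes from $\E_0$ to $\E_\phi$. The total loss is $n^{C\delta}$, and $\delta$ may be taken arbitrarily small.
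\end{proof}

\section{Random Toeplitz matrices\label{sec_toep}}

We now return to the original problem. Unless stated otherwise, the $X_k$ are standard complex Gaussian variables.

\subsection{Estimates for the inverse}
Let $G_n(z,w)=\sum_{k,l}(H_n^{-1})_{kl}z^kw^l$. The integral operator on $L^2(\T)$ with this kernel has the same nonzero singular values as $H_n^{-1}$. Realize $X_k=t(x^k)$ with $N=4n$ and $\phi=0$, and write $G=G_{n+1}$.

We have $t(G(\cdot,b)F)=F(b)$ for $F\in\cP_{n+1}$. So $G(\cdot,b)$ is a multiple of the orthogonal polynomial of degree $n$ for the weights $\tau_j(x_j-b)$, whose law is that of Proposition \ref{moments}. For these weights,
\[
Y(y,b)=\sqrt N\,|y-b|\,\frac{|G(y,b)|^2}{|G(b,b)|},
\]
and from now on $Y$ and $S_b$ have this meaning. Put
\[
W(b)=\int_{I_b}\frac{|G(y,b)|^2}{|G(b,b)|}\,d\sigma(y).
\]
Then $cS_b^{1/s}\le\sqrt n\,W(b)\le CS_b\sup_yY(y,b)^{1-s}$. As $s\to1$ we have $\vartheta\to3/4$. So Proposition \ref{moments} and the Paley--Zygmund inequality give, for every $\eps>0$, large $n$ and $d\ge n^{-4/5}$,
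\begin{gather}
\E\big[W(b)^2;\ \sup\nolimits_yY(y,b)\le n^4\big]\le n^{1/2+\eps}d^{3/2},\label{Wup}\\
\p\big(W(b)\ge n^{1/4-\eps}d^{3/4}\big)\ge n^{-\eps}.\label{Wlow}
\end{gather}

\begin{prop}\label{upper}
There are events $\mathcal A_n$ with $\p(\mathcal A_n^c)\le C/n$ such that
\[
\E\big[\|H_n^{-1}\|_{HS}^2;\mathcal A_n\big]\le n^{1/2+o(1)}.
\]
\end{prop}

\begin{proof}
We treat $H_{n+1}$. Let $D$ be its determinant and $\partial_j=\partial/\partial\tau_j$. Then
\[
G(x_j,x_k)^2=-\partial_j\partial_k\log D=\partial_j\log D\cdot(\partial_k\log D-\partial_k\log\partial_jD).
\]
By (\ref{wegner}) and (\ref{vp}), $\|G(x,y)\|_{L^r}\le C_r\sqrt n$ for all $x,y\in\T$ and $1\le r<2$.

For each dyadic $d\in[n^{-3/4}/2,1]$ choose $O(1/d)$ points $b$ with $|b|=1-d$, such that every $x\in\T$ is within $2d$ of one of them. Around each place the points $b_a=b+\frac d4e^{2\pi ia/m}$, $a\le m=\lceil20\log n\rceil$. Let $\mathcal A$ be the event that $\max|f_j|\le n$, $\sup_{\T^2}|G|\le n^3$ and $\sup_yY(y,b_a)\le n^4$ for all these points. By the bound just proved, (\ref{vp}) and Lemma \ref{crude}(c), $\p(\mathcal A^c)\le C/n$. Since $t(G(\cdot,b_a))=1$, on $\mathcal A$ we have $|G(b_a,b_a)|\ge n^{-8}$.

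On $\mathcal A$ we have $|G|^2\le n^{3/50}|G|^{2-1/50}$. So the pairs with $|x-y|\le n^{-3/4}$ contribute at most $n^{1/2}$ to the mean of $\iint|G|^2$.

For the other pairs, fix $b$ and let $a$ maximize $|G(b_a,b_a)|$. Taylor's expansion at $b$ gives
\[
\Big|\sum_{a'}e^{2\pi ia'/m}G(b_{a'},b_a)\Big|\le Cmn^34^{-m}.
\]
Hence $|G(b_{a'},b_a)|\ge|G(b_a,b_a)|/(2m)$ for some $a'\ne a$. By the Christoffel--Darboux formula, $[z,w]=(z-w)G(z,w)$ is the determinant of the values at $z$ and $w$ of a $\mathbb C^2$-valued function. Therefore
\[
[x,y][b_a,b_{a'}]=[x,b_a][y,b_{a'}]-[x,b_{a'}][y,b_a].
\]
It follows that the integral of $|G(x,y)|^2$ over $|x-b|\le2d$, $d\le|x-y|\le2d$ is at most $Cm^4W(b_a)W(b_{a'})$. By (\ref{Wup}), the mean of the sum of these integrals on $\mathcal A$ is at most $n^{1/2+o(1)}\sum_dd^{-1}d^{3/2}=n^{1/2+o(1)}$.
\end{proof}

In particular, for every $\eps\in(0,1)$ and large $n$,
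\begin{equation}\label{HS}
\p\big(\|H_n^{-1}\|_{HS}>n^{1/4+\eps}\big)\le n^{-\eps}.
\end{equation}

\begin{prop}\label{lower}
Let $0<\eta\le1/100$. For every large $n$ there is $n'\in\{n,n+1\}$ such that, with probability at least $n^{-\eta/6}$, the matrix $H_{n'}$ has at least $n^{\eta/3}$ singular values below $n^{-1/4+\eta}$.
\end{prop}

\begin{proof}
Let $d=1-|b|=n^{-\eta}$ and $V=\{F\in\cP_{n+1}:F(b)=0\}$. The inverse of the bilinear form $t(FF')$ on $V$ has the kernel $G^V=G-G(\cdot,b)\otimes G(\cdot,b)/G(b,b)$. Hence
\begin{equation}\label{rankone}
W(b)=\|\mathbf 1_{I_b}(G_{n+1}-G^V)\mathbf 1_{I_b}\| .
\end{equation}
We first show that $G^V$ is close to a copy of $G_n$.

Only $X_0,\ldots,X_{2n}$ matter here, so we may take $t$ to be complex white noise on $L^2(\T)$. Let $\xi(x)=x(x/\mu_b(x))^{1/n}$. This is a diffeomorphism of $\T$ at $C^2$ distance $O(d^{-2}/n)$ from the identity. Put $\mathcal CF=|\xi'|^{1/4}F\circ\xi$ and $\cU=\mu_b\mathcal C$. Then
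\[
t(\cU F\cdot\cU F')=\tilde t(FF'),\qquad\tilde t(F)=t(\mu_b^2|\xi'|^{1/2}F\circ\xi),
\]
and $\tilde t$ is again white noise. Let $\tilde H_n$ and $\tilde G_n$ correspond to $\tilde t$.

Let $P_+$ be the Riesz projection. The operator $\mathcal CP_+\mathcal C^{-1}-P_+$ has the kernel
\[
\frac{|\xi'(x)|^{1/4}|\xi'(y)|^{3/4}}{1-\xi(x)\overline{\xi(y)}}-\frac1{1-x\bar y}=O(d^{-2}/n).
\]
The space $V^\perp$ is the sum of $\mu_b(H^2)^\perp$ and $x^{n+1}H^2$, and the cosine of the angle between them is $|b|^{n+1}=o(1)$. For $F\in\cP_n$ we have $\bar\mu_b\,\cU F=\mathcal CF$ and $x^{-n-1}\cU F=\mathcal C(x^{-n}F)$. So if $\cU_1F$ denotes the projection of $\cU F$ onto $V$, then $\|\cU-\cU_1\|_{HS}\le Cd^{-2}/n$ on $\cP_n$. In particular $\cU_1$ maps $\cP_n$ onto $V$.

Write $[t(\cU_1x^k\cdot\cU_1x^l)]_{k,l<n}=\tilde H_n+E$. Both $\sum_k|\cU x^k|^2$ and $\sum_k|\cU_1x^k|^2$ are at most $Cn$ pointwise, so $\E\|E\|_{HS}^2\le Cd^{-4}/n$. By (\ref{HS}), with probability $1-O(n^{-1/100})$ we have $\|E\|\le n^{-0.4}$ and $\|\tilde H_n^{-1}\|\le n^{0.26}$. Since $G^V=\cU_1(\tilde H_n+E)^{-1}\cU_1^T$, on this event
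\[
\|G^V-\cU\tilde G_n\cU^T\|\le n^{1/8}.
\]

Let $\eps=\eta/1000$, $\Sigma=\frac14n^{1/4-\eps}d^{3/4}$, and let $I$ be the arc $I_b$ doubled. By (\ref{Wlow}), (\ref{rankone}) and (\ref{HS}), for one of $n'\in\{n,n+1\}$ we have, with probability at least $n^{-\eps}/4$,
\[
\|\mathbf 1_IG_{n'}\mathbf 1_I\|\ge\Sigma\qquad\text{and}\qquad\|G_{n'}\|_{HS}\le2n^{1/4+2\eps}.
\]
The law of $G_{n'}$ is invariant under rotations of $\T$. So, with probability at least $n^{-\eps}/8$, these inequalities hold for a proportion at least $n^{-\eps}/8$ of the rotations of $I$.

Let $G_{n'}=\sum_l\varsigma_l\,u_l\otimes u_l'$ be the singular value decomposition, and let $k$ be the number of $\varsigma_l>\Sigma/2$. Then
\[
\|\mathbf 1_IG_{n'}\mathbf 1_I\|\le\frac\Sigma2+\sum_{\varsigma_l>\Sigma/2}\varsigma_l\|\mathbf 1_Iu_l\|\,\|\mathbf 1_Iu_l'\| .
\]
The average of the sum over all rotations of $I$ is at most $Cd\sqrt k\,\|G_{n'}\|_{HS}$. On our event this gives $\sqrt k\ge cn^{-4\eps}d^{-1/4}$, so $k\ge n^{\eta/3}$. Finally $2/\Sigma\le n^{-1/4+\eta}$.
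\end{proof}

\subsection{Proof of main results\label{sec_main}}
To compare different dimensions, let $\cN_n(x)$ be the number of singular values of $T_n/(2\sqrt n)$ not exceeding $x$.

\begin{lemma}\label{glue}
Let $n=n_1+n_2$. One can couple $T_n$ with independent copies of $T_{n_1}$ and $T_{n_2}$ so that, off a rare event, for all $x\le1/2$,
\[
\sum_{a=1,2}\cN_{n_a}(x-n^{-3})-C\log^2n\le\cN_n(x)\le\sum_{a=1,2}\cN_{n_a}(x+n^{-3})+C\log^2n .
\]
\end{lemma}

\begin{proof}
Let $N=4n$, $U=[N^{-1/2}e^{2\pi ijk/N}]_{1\le j\le N,\,0\le k<n}$, $\Pi_n=UU^*$ and $f={\rm diag}(f_j)$. We may take $T_n=\sqrt N\,U^*fU$. For $x<1$, $\cN_n(x)$ then counts the singular values of $\Pi_nf\Pi_n+1-\Pi_n$ not exceeding $x$. Use the first $4n_1$ variables $f_j$ for $T_{n_1}$ and the others for $T_{n_2}$. Since $\max|f_j|\le n$ off a rare event, it is enough to show that $\Pi_n-\Pi_{n_1}\oplus\Pi_{n_2}$ is within $n^{-5}$ in norm of a matrix of rank $C\log^2n$.

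The diagonal entries of $\Pi_n$ equal $1/4$, and the others are
\[
\frac{1-i^{\,j-l}}{N(1-e^{2\pi i(j-l)/N})}.
\]
So in each of its four blocks the difference has entries $(1-i^{\,j-l})F(j-l)$ with $F$ meromorphic. In the diagonal blocks the poles at $0$ cancel. In every block the nearest poles lie one unit beyond the two extreme values of $j-l$, which are attained at two corners, and $F$ is bounded at distance $1/2$ or more from its poles. Cut the block into $O(\log n)$ rectangles, on each of which $j-l$ varies by at most a tenth of its distance to the poles. On each rectangle replace $F$ by a Taylor polynomial of degree $C\log n$. This has rank $O(\log n)$ and changes the entries by at most $n^{-7}$.
\end{proof}

\begin{theorem}\label{main1}
Let $X_k$, $k\in\mathbb Z$, be i.i.d.\ standard complex Gaussian variables. Then for every $\eps>0$,
\[
\lim_{n\to\infty}\p\big(n^{1/4-\eps}\le\|T_n^{-1}\|\le n^{1/4+\eps}\big)=1,
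\]
and $\log(\|T_n\|\|T_n^{-1}\|)/\log n\to3/4$ in probability. The same is true for $H_n$.
\end{theorem}

\begin{proof}
The upper bound is (\ref{HS}). For the lower bound, apply Proposition \ref{lower} with $k=\lfloor n^{1-\eta}\rfloor$ in place of $n$, obtaining $k'\in\{k,k+1\}$. By repeated use of Lemma \ref{glue}, split off $B=\lfloor n/(2k')\rfloor$ independent blocks of size $k'$. Since $Bk^{-\eta/6}\to\infty$, with probability tending to one at least $Bk^{-\eta/6}/2$ blocks satisfy the conclusion of the proposition. Then
\[
\cN_n(k^{-3/4+\eta})\ge B\big(k^{\eta/6}/2-C\log^2n\big)>0,
\]
so $\|T_n^{-1}\|\ge n^{1/4-2\eta}$. Finally $\|T_n\|=n^{1/2+o(1)}$ in probability, as it lies between the length of a column and $\sqrt N\max|f_j|$.
\end{proof}

\begin{theorem}\label{main2}
The limiting spectral distribution of random Hankel matrices satisfies
\[
\lim_{x\to0^+}\frac{\log\gamma_H([-x,x])}{\log x}=\frac43 .
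\]
\end{theorem}

\begin{proof}
Put $F_n=\E\cN_n/n$ and $F(x)=\gamma_H([-2x,2x])$. We first check that $F_n\to F$ weakly, although our entries are complex. By \cite[Section 3.3]{BDJ}, $\gamma_H$ is determined by its moments, and its $2k$-th moment is a sum over the pairings of the $2k$ cyclic forms $i_l+i_{l+1}$. A pairing contributes the limit of $n^{-k-1}$ times the number of $(i_l)\in\{0,\ldots,n-1\}^{2k}$ for which paired forms agree. The only linear relation among the forms is the alternating sum. So the $k$ equations are independent, and the contribution is zero, unless each pair joins an odd and an even position. These are exactly the pairings in Wick's formula for $\E\tr(H_n\bar H_n)^k$.

Applying Lemma \ref{glue} along the sequence $n,2n,4n,\ldots$ and summing the errors, we get for $x\le1/4$
\[
F_n(x-n^{-2})-\frac{C\log^2n}n\le F(x)\le F_n(x+n^{-2})+\frac{C\log^2n}n .
\]
Since $\cN_n(x)\le\min(n,4nx^2\|T_n^{-1}\|_{HS}^2)$, Proposition \ref{upper} gives $F(n^{-3/4})\le n^{-1+o(1)}$. Proposition \ref{lower} gives $F(n^{-3/4+\eta})\ge1/n$ for every small $\eta$ and all large $n$. As $F$ is monotone, the theorem follows.
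\end{proof}

\begin{cor}
The law $\gamma_H$ has no density which is H\"older continuous at $0$ with an exponent greater than $1/3$. Moreover, let the $X_k$ be any i.i.d.\ real variables of variance one, and let $\varsigma_{n,u}$ be the $\lceil un\rceil$-th smallest singular value of $n^{-1/2}H_n$. For every $\eps>0$ and all sufficiently small $u>0$,
\[
u^{3/4+\eps}\le\liminf_{n\to\infty}\varsigma_{n,u}\le\limsup_{n\to\infty}\varsigma_{n,u}\le u^{3/4-\eps}\quad\text{a.s.}
\]
\end{cor}

\begin{proof}
A density which is H\"older continuous at $0$ with exponent $a$ gives $[-x,x]$ mass either of order $x$ or $O(x^{1+a})$, so $a\le1/3$ by Theorem \ref{main2}. The second statement follows from Theorem \ref{main2} and the almost sure convergence of the spectral measure \cite[Theorem 1.2]{BDJ}.
\end{proof}

\paragraph{Problem} Does $n^{-1/4}\|T_n^{-1}\|$ converge in distribution? Does $\gamma_H$ have a density asymptotic to a constant times $|x|^{1/3}$ at zero?

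\subsection{Final remarks}
Theorem \ref{main2} holds for every entry distribution with finite variance, but Theorem \ref{main1} is proved only for complex Gaussian entries. We expect the same exponent for real and non-Gaussian entries. Our proof uses the independence of the weights $\tau_j$ and the invariance of their phases, so it does not cover these cases. Nor does it apply to the symmetric matrices $[X_{|i-j|}]$, for which the weights are real and the exponent need not be the same.

\end{document}
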